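# Highly connected manifolds with odd Euler characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there are arbitrarily highly connected closed smooth manifolds of signature 1, and hence of odd Euler characteristic. We also show that for each ℓ, one fixed power of every closed manifold is unoriented bordant to an ℓ-connected manifold. Finally, we exhibit 4-orientable and 5-orientable manifolds with odd Euler characteristic in the smallest possible dimensions, 32 and 64. This answers questions of Hoekzema and of Hoekzema–Stehouwer–Veselá.

## 1. Introduction

All manifolds are smooth, closed and of positive dimension. Following Hoekzema [H1], a manifold is *k-orientable* if $w_i=0$ for $0<i<2^k$. Thus 1-orientable means orientable, 2-orientable means spin, and every $(2^k-1)$-connected manifold is $k$-orientable.

### Previous results

Hoekzema [H1] proved that a $k$-orientable manifold with odd Euler characteristic has dimension divisible by $2^{k+1}$. For $k\le 3$ all these dimensions are realized by powers of the real, complex, quaternionic and Cayley projective planes.

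She asked whether there is a 4-orientable manifold with odd Euler characteristic, and whether there is an 8-connected one. In [H2] she asked for a 4-orientable example of dimension 32. She also showed there that the Rosenfeld plane EVI is 3-orientable, and left its 4-orientability undecided. The existence question for every $k\geq4$ is Open Question 2.30 of [HSV].

To my knowledge the best previous examples were 3-orientable and 7-connected, as the Cayley plane is.

### New results

**Theorem A.**

1. The quaternionic Grassmannian $\mathrm{Gr}_2(\mathbb H^6)$ is 4-orientable. It has dimension 32 and Euler characteristic 15.
2. The Rosenfeld plane $\mathrm{EVI}=E_7/(\mathrm{Spin}(12)\cdot \mathrm{Sp}(1))$ is 5-orientable. It has dimension 64 and Euler characteristic 63.

Consequently, for $k=4,5$, there is a $k$-orientable $n$-manifold with odd Euler characteristic if and only if $2^{k+1}$ divides $n$.

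**Theorem B.** Let $\ell\ge1$.

1. For each prime $p$ there is an integer $j$ with the following property. For every even-dimensional stably complex manifold $M$, the power $M^{p^j}$ has the same Chern numbers mod $p$ as some $\ell$-connected stably complex manifold.
2. There is an integer $j$ such that, for every manifold $M$, the power $M^{2^j}$ is unoriented bordant to an $\ell$-connected manifold.

In particular, $\ell$-connected manifolds with odd Euler characteristic exist in every dimension divisible by a certain power of 2 depending on $\ell$. So $k$-orientable manifolds with odd Euler characteristic exist for every $k$.

**Theorem C.** For every $\ell$ there is an $\ell$-connected stably complex manifold of signature 1.

More generally, let $\varphi:\pi_*MU\to\mathbb Z$ be a genus with characteristic series $Q(t)\in1+t\mathbb Q[[t]]$. The following are equivalent.

* (i) For every $\ell$ there is an $\ell$-connected stably complex manifold $M$ with $\varphi(M)=1$.
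* (ii) $\log Q(t)$ is not a polynomial, and no prime divides all the values of $\varphi$ in positive degrees.

The proofs of Theorems B and C use the thick subcategory theorem and give no explicit dimension. I do not know whether dimension $2^{k+1}$ itself is attained for $k\ge6$.

### Method and credit

McTague [McT] studies string bordism by comparing two descriptions of characteristic numbers. One comes from Borel–Hirzebruch root calculations. The other comes from the $BP$-homology of Wilson spaces. He links them by restricting bundles to products of copies of $\mathbb{CP}^\infty$ and finding the divisibility of the classes $s_n$ from Kummer's theorem.

We follow him in using Wilson spaces, and our root and Kummer calculations resemble his. A root calculation gives Theorem A. For Theorems B and C we use bordism over an arbitrarily highly connected Wilson space. The Kummer calculation (Lemma 3.2) shows that the stabilizer of its Thom class in the algebra of reduced powers is finite. We show that this finiteness suffices to produce manifolds, without computing the bordism ring.

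Several other ideas are borrowed.

* Ring spectra built from Wilson spaces appear in [CHY].
* Smashing a bordism spectrum with a finite complex to obtain copies of $BP$ is an idea of Hovey–Ravenel [HR]; see also [Ca].
* The finite complex comes from J. Smith's idempotent construction [R2, Appendix C].
* Lemma 5.2 adapts the determinant argument for geometric reductivity [Hab].
* Lemma 5.3 is a descent argument of the kind used in [HS] and [MNN].

Hovey [Hov] studied $v_n$-elements in connective bordism rings and the $\hat A$-genus of highly connected manifolds. I claim no novelty for the finite-height case, Case 2 of Lemma 6.2. The parity problem is not of finite height: the signature has formal group law $(x+y)/(1+xy)$, whose 2-series vanishes mod 2.

## 2. Proof of Theorem A

In this section cohomology has coefficients in $\mathbb F_2$.

Let $G$ be a compact connected Lie group, and let $H$ be a closed connected subgroup containing a maximal torus $T$. We use the following facts from [BH]. First, $\chi(G/H)$ is the index of the Weyl group of $H$ in that of $G$. Second, let $S$ contain one root from each pair $\pm\alpha$ of roots of $G$ that are not roots of $H$. The tangent bundle of $G/H$ pulls back to $G/T$ as the sum of the complex line bundles of the roots in $S$. So $w(G/H)$ pulls back to

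$$\prod_{\alpha\in S}(1+\bar\alpha)\in H^*(G/T),\tag{1}$$

where $\bar\alpha$ is the mod 2 first Chern class of the line bundle of $\alpha$. It depends additively on the character $\alpha$.

### The Grassmannian

Let $M=\mathrm{Sp}(6)/(\mathrm{Sp}(2)\times \mathrm{Sp}(4))$. It has dimension 32 and $\chi(M)=\binom62=15$. The base and fibre of $\mathrm{Sp}(6)/T\to M$ have cohomology in even degrees, so pullback is injective.

Here $S=\{x_i\pm x_j: 1\le i\le2<j\le6\}$. Put $y_i=\bar x_i^{\,2}$, a class of degree 4. The elementary symmetric functions of $y_1,\dots,y_6$ vanish in $H^*(\mathrm{Sp}(6)/T)$, so $\prod_{j=1}^6(X+y_j)=X^6$. Put $q_1=y_1+y_2$ and $q_2=y_1y_2$. Then (1) equals

$$\prod_{i\le2<j}(1+y_i+y_j)=\prod_{i=1}^2\frac{(1+y_i)^6}{1+y_1+y_2}=\left(\frac{(1+q_1+q_2)^3}{1+q_1}\right)^2 .$$

The expression in parentheses is 1 plus terms of degree at least 8. Hence $w_i(M)=0$ for $0<i<16$.

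### The Rosenfeld plane

Let $G=E_7$ be simply connected, with weight lattice $\Lambda$, root lattice $\Lambda_0$ and highest root $\theta$. Normalize the roots to have squared length 2. Then $[\Lambda:\Lambda_0]=2$, and nonzero vectors of $\Lambda$ have squared length at least $3/2$.

Let $M=G/H=\mathrm{EVI}$. The roots of $H$ are $\pm\theta$ and the 60 roots orthogonal to $\theta$. So we may take
$$S=\{\text{roots }\alpha:(\alpha,\theta)=1\},\qquad |S|=32.$$
Thus $\dim M=64$, and $\chi(M)=2903040/46080=63$.

**Step 1: $w_i(M)$ pulls back to zero on $G/T$ for $0<i<32$.**

The subspace $\Lambda_0/2\Lambda\subset\Lambda/2\Lambda$ has dimension 6. The equation $(\lambda,\theta)\equiv1 \pmod 2$ defines an affine hyperplane $A$ in it. This hyperplane has 32 elements, and $S$ maps to it.

The map $S\to A$ is injective. Indeed, suppose that $\alpha\ne\beta$ lie in $S$ and $\alpha-\beta\in2\Lambda$. Then $(\alpha-\beta,\alpha)=2-(\alpha,\beta)$ is even. Since $\beta\neq\pm\alpha$, this forces $(\alpha,\beta)=0$. But then $(\alpha-\beta)/2\in\Lambda$ has squared length 1, which is impossible. So $S\to A$ is a bijection.

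Write $A=a+U$, with $U$ a linear subspace of dimension 5. Over the symmetric algebra of $\Lambda/2\Lambda$, the Dickson polynomial $D(X)=\prod_{u\in U}(X+u)$ is additive. It has the form $\sum_{i=0}^5c_iX^{2^i}$, where $c_i$ has polynomial degree $32-2^i$. Therefore
$$\prod_{\lambda\in A}(1+\lambda)=D(1+a)=D(1)+D(a)$$
is 1 plus terms of polynomial degree at least 16. These terms have cohomological degree at least 32, so Step 1 follows from (1).

**Step 2: the kernel of the pullback.**

Nakagawa [Na] proved the following; it is also reproduced in [H2]. The ring $H^*(M)$ is generated by classes $y_2,y_3,y_{12},y_{16},y_{20}$, now indexed by degree, and $Sq^1y_2=y_3$. The ideal of relations is generated by
$$y_3^3,\qquad y_2y_{16}+y_3^2y_{12}+y_2^6y_3^2,$$
and elements of degree at least 19. In particular
$$H^1=0,\quad H^3=\langle y_3\rangle,\quad H^5=\langle y_2y_3\rangle,\quad H^{13}=\langle y_2^5y_3\rangle,\quad y_2^6y_3^2\ne0.\tag{2}$$

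Let $H'\subset H$ be the centralizer in $G$ of the coroot circle of $\theta$. Then $Z=G/H'$ is a flag manifold, and $Z\to M$ is a 2-sphere bundle. Since $H^3(Z)=0$, the Gysin sequence shows that its mod 2 Euler class is $y_3$. Hence the kernel of $H^*(M)\to H^*(Z)$ is the ideal $(y_3)$.

The base and fibre of $G/T\to Z$ have cohomology in even degrees, so $H^*(Z)\to H^*(G/T)$ is injective. By Step 1,
$$w_i(M)\in(y_3)\qquad\text{for }0<i<32.\tag{3}$$

**Step 3: the classes vanish.**

Suppose that the first nonzero Stiefel–Whitney class $w_n$ of positive degree has $n<32$. By Wu's formula, $n$ is a power of 2. By (2) and (3), either $n=8$ and $w_8=y_2y_3^2$, or $n=16$ and $w_{16}=y_2^5y_3^2$.

The classes $y_2^4$ and $y_3^2$ are annihilated by $Sq^1$ and $Sq^2$. So in both cases $Sq^2w_n=y_2w_n$, which is nonzero by (2).

On the other hand $w_1=\dots=w_4=0$. For $i\le4$ and $i\le j$, Wu's formula therefore reads $Sq^iw_j=\binom{j-1}{i}w_{i+j}$. Hence
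$$0=Sq^4w_{n-2}=\tbinom{n-3}{4}w_{n+2}.$$
The coefficient is 5 or 715, so $w_{n+2}=0$. Then $Sq^2w_n=\binom{n-1}2w_{n+2}=0$, a contradiction. Thus EVI is 5-orientable.

Products of $k$-orientable manifolds are $k$-orientable. The last assertion of Theorem A follows by taking powers and applying Hoekzema's divisibility theorem. ∎

## 3. Bordism over a Wilson space

Fix $\ell$, and choose $r\ge2$ with $2r-1\ge\ell$. Put
$$W=\Omega^\infty\Sigma^{2r}MU.$$
This space is $(2r-1)$-connected and of finite type. By Wilson's theorem [Wi, RW], **$H_*(W;\mathbb Z)$ is free abelian and concentrated in even degrees.**

Let $x\in MU^2(\mathbb{CP}^\infty)$ be the orientation class, $L$ the universal line bundle, and $\beta\in\pi_2ku$ the Bott class. Let $\tau:MU\to ku$ be the ring map with $\beta\tau(x)=L-1$. Its formal group law is $s+t+\beta st$. So the coefficient $z\in\pi_2MU$ of $st$ in the universal formal group law satisfies $\tau(z)=\beta$.

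The map $\beta^{r-1}\tau:\Sigma^{2r}MU\to\Sigma^2ku$ gives an infinite loop map
$$f:W\to BU.$$
A class $y\in MU^{2r}(Y)$ is a map $Y\to W$, and $f\circ y$ classifies the virtual bundle $\beta^r\tau(y)$.

Let $R$ be the Thom spectrum of $f$. It is a commutative ring spectrum with a ring map $\iota:R\to MU$ [LMS, Chapter IX]. Its integral homology is free, even and of finite type.

**Lemma 3.1.** If $n\ge2\ell+2$ and $y\in\pi_nR$, then $\iota(y)$ is represented by an $\ell$-connected stably complex manifold.

*Proof.* By Pontryagin–Thom, $y$ is represented by a manifold $M$ with a lift $M\to W$ of its stable normal bundle. Surgery below the middle dimension makes this map $\lfloor n/2\rfloor$-connected without changing $y$ [Kr, §3]. Then $\pi_iM\cong\pi_iW=0$ for $i\le\ell$. ∎

From now on fix a prime $p$, and let $H_*$ denote homology with coefficients in $\mathbb F_p$. Write $H_*BU=\mathbb F_p[b_1,b_2,\dots]$, where $b_n$ is the image of the standard generator of $H_{2n}\mathbb{CP}^\infty$. Put $q=p^{r-1}$.

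**Lemma 3.2.** The image of $\iota_*:H_*R\to H_*MU$ contains:

* (a) the $q$-th power of every element;
* (b) an indecomposable element of degree $2(p^i-1)$, for every $i\ge r$.

*Proof.* The Thom isomorphism is multiplicative, so it suffices to prove both statements for $f_*:H_*W\to H_*BU$.

(a) Put $u=L-1$ and write $L^p-1=pu-u^2g(u)$ with $g\in\mathbb Z[u]$. Modulo $L^p-1$ we have $pu\equiv u^2g(u)$. By iteration,
$$qu\equiv\xi:=u^rg(u)^{r-1}\pmod{L^p-1}.$$
Write $\xi=\sum_{j\ge r}a_ju^j$. The map $\xi:\mathbb{CP}^\infty\to BU$ factors through $f$, by the class $\sum a_jz^{j-r}x^j\in MU^{2r}(\mathbb{CP}^\infty)$.

The difference $\xi-qu$ is an integer combination of the bundles $L^{m+p}-L^m$. Each of these has total Chern class 1 mod $p$. Hence $\xi$ and $qu$ induce the same map on mod $p$ cohomology, and so on homology.

The image of the map induced by $qu$ is spanned by the coefficients of
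$$\Big(1+\sum b_nt^n\Big)^q=1+\sum b_n^qt^{nq}.$$
So the subring $\operatorname{im}f_*$ contains every $b_n^q$, and hence every $q$-th power.

(b) Let $n=p^i-1$. The class $s_n=n!\,\mathrm{ch}_n\in H^{2n}(BU;\mathbb Z)$ is primitive, so it annihilates decomposable homology classes. It suffices to show that $f^*s_n\neq0$ mod $p$.

The class $x_1\cdots x_r\in MU^{2r}((\mathbb{CP}^\infty)^r)$ lifts the bundle $\prod_j(L_j-1)$ to $W$. With $t_j=c_1(L_j)$,
$$s_n\Big(\prod_j(L_j-1)\Big)=\sum_{\substack{n_1+\dots+n_r=n\\ n_j\ge1}}\frac{n!}{n_1!\cdots n_r!}\;t_1^{n_1}\cdots t_r^{n_r}.$$
Take $n_j=(p-1)p^{j-1}$ for $j<r$, and $n_r=p^i-p^{r-1}$. There are no carries when these numbers are added in base $p$. By Kummer's theorem the corresponding coefficient is prime to $p$. ∎

## 4. A finite complex that splits $R$

**Proposition 4.1.** There is a finite $p$-local spectrum $X$ such that:

* $H_*(X;\mathbb Z_{(p)})$ is nonzero, free and even;
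* $R\wedge X$ is a wedge of suspensions of $BP$.

Let $P$ be the quotient of the mod $p$ Steenrod algebra by the two-sided ideal generated by the Bockstein. Then $P\cong H^*BP$. The dual Hopf algebra $P_*$ is polynomial, with one generator in each degree $2(p^i-1)$, $i\geq1$. The homology of a spectrum with even homology is a left $P_*$-comodule. The Thom class gives a surjection of comodule algebras $H_*MU\to P_*$.

We use four standard facts about connected graded Hopf algebras (see [MM]).

* Such an algebra is free over any sub-Hopf algebra.
* If it is finite-dimensional, it is self-injective.
* The tensor product of a free module with any module is free.
* Bounded-below projective modules are free.

Let $B\subset P_*$ be the image of $H_*R$.

**Lemma 4.2.** There is a finite-dimensional sub-Hopf algebra $K\subset P$ such that $B$ is dual to $P\otimes_K\mathbb F_p$.

*Proof.* The subalgebra $B$ is a left subcomodule of $P_*$. So for $b$ in its augmentation ideal $B^+$,
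$$\Delta b\in b\otimes1+P_*\otimes B^+.\tag{4}$$
Thus $K_*=P_*/B^+P_*$ is a quotient Hopf algebra.

The indecomposables of $H_*MU$ are one-dimensional in each positive even degree, and they surject onto those of $P_*$. By Lemma 3.2(b), $K_*$ is therefore finitely generated. By Lemma 3.2(a), its elements of positive degree are nilpotent. Hence $K_*$ is finite-dimensional. Let $K\subset P$ be its dual.

The dual of $P\otimes_K\mathbb F_p$ is
$$B'=\{b\in P_*:\Delta b\text{ maps to }b\otimes1\in P_*\otimes K_*\}.$$
By (4), $B\subset B'$.

Since $P$ is free over $K$, the spaces $B'\otimes K_*$ and $P_*$ have the same dimension in each degree. By the graded Nakayama lemma, a linear section of $P_*\to K_*$ gives a surjection $B\otimes K_*\to P_*$. So the inclusion $B\otimes K_*\subset B'\otimes K_*$ is an equality, and $B=B'$. ∎

**Lemma 4.3** (Smith's construction). There is a finite $p$-local spectrum $X$, with nonzero, free, even $\mathbb Z_{(p)}$-homology, such that $H^*X$ is free over $K$.

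*Proof.* Give $MU$ a cell structure with even cells. Let $Y$ be the $p$-localization of a finite skeleton whose dimension is at least the top degree of $K$. The Thom class generates a free $K$-submodule of $H^*Y$. By self-injectivity,
$$H^*Y=K\oplus U$$
as $K$-modules. Put $m=\dim H^*Y$, so that $\dim U<m$.

Consider the partition
$$\lambda=\big((p-1)m,\,(p-1)(m-1),\,\dots,\,p-1\big),$$
and let $n$ be its size. Take a box in the row of length $(p-1)a$ and in column $(p-1)b-c$, where $1\le b\le a$ and $0\le c\le p-2$. Its hook length is $p(a-b)+c+1$, which is prime to $p$.

The Young symmetrizer of $\lambda$, divided by the product of the hook lengths, is therefore an idempotent $e\in\mathbb Z_{(p)}[\Sigma_n]$ [FH, Lecture 4]. Let $X$ be the retract of $Y^{\wedge n}$ that it defines. This is a finite $p$-local spectrum with free even homology, and $H^*X=(H^*Y)^{\otimes n}e$. No signs occur, because all degrees are even.

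The rank of an idempotent matrix over $\mathbb Z_{(p)}$ is the same over $\mathbb F_p$ as over $\mathbb Q$. So for a finite-dimensional $\mathbb F_p$-vector space $E$, the dimension of $E^{\otimes n}e$ is that of the Schur functor $S_\lambda(\mathbb Q^{\dim E})$. This vanishes exactly when $\dim E<m$ [FH, Theorem 6.3]. Hence $H^*X\ne0$ and $U^{\otimes n}e=0$.

Finally, write $(H^*Y)^{\otimes n}=U^{\otimes n}\oplus F$, where $F$ is the sum of the tensor products with at least one factor $K$. Both summands are stable under $K$ and $\Sigma_n$, and $F$ is $K$-free. So $H^*X=Fe$ is projective, and hence free, over $K$. ∎

*Proof of Proposition 4.1.* Take $X$ as in Lemma 4.3. The dual of $B\otimes H_*X$ is
$$(P\otimes_K\mathbb F_p)\otimes H^*X\cong P\otimes_KH^*X,$$
which is $P$-free.

Let $\mathfrak a$ be the kernel of $H_*R\to B$. It is an ideal and a subcomodule, concentrated in positive degrees. Each quotient $G_i=\mathfrak a^i/\mathfrak a^{i+1}$ is a $B$-module in the category of comodules. The unit and the action exhibit $G_i$ as a comodule retract of $B\otimes G_i$.

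Consequently $(G_i\otimes H_*X)^*$ is a retract of the free $P$-module $(B\otimes H_*X)^*\otimes G_i^*$, and so is projective.

The $\mathfrak a$-adic filtration is finite in each degree. Dualizing it gives an exhaustive increasing filtration of $H^*(R\wedge X)$ with projective quotients. So $H^*(R\wedge X)$ is projective, and hence free, over $P$.

Choose a homogeneous $P$-basis. Since $R\wedge X$ has free even homology, its Atiyah–Hirzebruch spectral sequence for $BP$-cohomology collapses. Each basis element therefore lifts to a map $R\wedge X\to\Sigma^{n_\alpha}BP$. There are finitely many basis elements in each degree, so we obtain a map
$$R\wedge X\to\prod_\alpha\Sigma^{n_\alpha}BP\simeq\bigvee_\alpha\Sigma^{n_\alpha}BP.$$
It is an isomorphism on mod $p$ cohomology. Both sides are $p$-local, bounded below and of finite type, so it is an equivalence. ∎

## 5. Lifting powers to manifolds

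Put $\Gamma=BP_*BP$ and $C=BP_*R$. Then $C$ is a commutative $\Gamma$-comodule algebra concentrated in even degrees. In this section tensor products are over $BP_*$.

An element $c$ of a comodule is *primitive* if its coaction is $\psi(c)=1\otimes c$. Write $\mathcal H^s(M)=\operatorname{Ext}^{s,*}_\Gamma(BP_*,M)$, so that $\mathcal H^0(M)$ consists of the primitives. Let $h$ denote the $BP$-Hurewicz map.

**Theorem 5.1.** There is an integer $j_0$, depending only on $p$ and $r$, with the following property. Let $J\subset C$ be a homogeneous ideal that is a subcomodule and contains $p$. Let $c\in C/J$ be a homogeneous primitive. Then there is $y\in\pi_*R$ with
$$h(y)\equiv c^{\,p^{j_0}}\pmod J.$$

Let $X$ be as in Proposition 4.1, and put $V=BP_*X$. This is a free $BP_*$-module of finite rank $d\geq1$. Write $d=p^ad'$ with $p\nmid d'$. Let $V^\vee=BP_*(DX)$ be the dual comodule.

We first claim that for every $C$-module $M$ in the category of comodules,
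$$\mathcal H^s(V\otimes M)=0\qquad\text{for }s>0.\tag{5}$$
Indeed, $V\otimes M$ is a retract of $V\otimes C\otimes M$. By Proposition 4.1, $V\otimes C=BP_*(X\wedge R)$ is a sum of suspensions of $\Gamma$. The tensor product of $\Gamma$ with any comodule is isomorphic to an extended comodule. Extended comodules have no higher cohomology [R1, Appendix A1]. This proves (5).

**Lemma 5.2.** For $J$ and $c$ as in Theorem 5.1, the element $c^{p^a}$ lifts to a homogeneous primitive of $C$.

*Proof.* By duality, $\operatorname{Hom}_\Gamma(V^\vee,M)=\mathcal H^0(V\otimes M)$, where maps of all degrees are allowed. By (5), $\mathcal H^1(V\otimes J\otimes V^\vee)=0$. So the comodule map
$$V^\vee\to(C/J)\otimes V^\vee,\qquad v\mapsto c\otimes v,$$
lifts to a homogeneous comodule map $\phi:V^\vee\to C\otimes V^\vee$.

Choose a homogeneous basis $e_1,\dots,e_d$ of $V^\vee$, ordered by degree. Write
$$\phi(e_i)=\sum_jy_{ij}\otimes e_j,\qquad\psi(e_i)=\sum_jg_{ij}\otimes e_j.$$
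The matrix $Y=(y_{ij})$ reduces to $c\cdot\mathrm{Id}$ modulo $J$. The matrix $G=(g_{ij}\otimes 1)$ is unitriangular, and hence invertible.

The condition that $\phi$ is a comodule map is the matrix identity
$$\psi(Y)\,G=G\,(1\otimes Y)$$
over the commutative ring $\Gamma\otimes C$. Thus $\psi(Y)$ and $1\otimes Y$ have the same characteristic polynomial.

Both $\psi$ and $1\otimes(-)$ are ring homomorphisms $C\to\Gamma\otimes C$. It follows that every coefficient of the characteristic polynomial of $Y$ is primitive.

In particular, the sum of the principal minors of $Y$ of size $p^a$ is primitive. It is homogeneous, and it reduces to $\binom d{p^a}c^{p^a}$ modulo $J$. By Lucas's theorem $\binom d{p^a}\equiv d'\pmod p$, so this binomial coefficient is a unit in $\mathbb Z_{(p)}$. Dividing by it gives the required lift. ∎

**Lemma 5.3.** There is an integer $b$ such that, for every homogeneous primitive $w\in C$, the power $w^{p^b}$ lies in the image of $h:\pi_*R_{(p)}\to C$.

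*Proof.* Work $p$-locally. Let $F$ be the fibre of the unit $S\to BP$. Call a spectrum $Y$ *nilpotent* if the natural map $F^{\wedge N}\wedge Y\to Y$ is null for some $N\geq1$.

Nilpotent spectra are closed under suspensions, desuspensions and retracts. They are also closed under extensions. To see this, let $Y'\to Y\to Y''$ be a cofibre sequence whose outer terms have exponents $N'$ and $N''$. Then $F^{\wedge N''}\wedge Y\to Y$ factors through $Y'$, and so $N'+N''$ is an exponent for $Y$.

Hence the finite $p$-local spectra $Y$ for which $R\wedge Y$ is nilpotent form a thick subcategory. It contains $X$, since a wedge of suspensions of $BP$ is nilpotent with exponent 1.

By the thick subcategory theorem [HS, Theorem 7], a thick subcategory of finite $p$-local spectra that contains a rationally nontrivial spectrum contains the sphere. So $R$ is nilpotent. Let $N$ be an exponent for it.

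Consider the Adams–Novikov spectral sequence of the tower $\{F^{\wedge s}\wedge R\}$. It is multiplicative and has $E_2^s=\mathcal H^s(C)$ [R1, §§2.2–2.3].

The composite of coevaluation and evaluation
$$C\to V\otimes V^\vee\otimes C\to C$$
is multiplication by $d$. By (5), $p^a$ therefore annihilates $E_2^s$ for all $s>0$. The same then holds on every later page.

For $t\geq2$ and $v\in E_t^0$, the Leibniz rule gives
$$d_t(v^{p^a})=p^av^{p^a-1}d_t(v)=0.$$
Put $b=a(N-1)$. Applying this formula for $t=2,\dots,N$ shows that $w^{p^b}$ survives to $E_{N+1}$.

Now use the exact sequence
$$\pi_*R\xrightarrow{\,h\,}BP_*R\xrightarrow{\,\partial\,}\pi_{*-1}(F\wedge R).$$
Survival to $E_{N+1}$ means that $\partial(w^{p^b})$ lifts to $\pi_{*-1}(F^{\wedge(N+1)}\wedge R)$. The map $F^{\wedge(N+1)}\wedge R\to F\wedge R$ is null. So $\partial(w^{p^b})=0$, and $w^{p^b}$ lies in the image of $h$. ∎

*Proof of Theorem 5.1.* Take $j_0=a+b$. Lemmas 5.2 and 5.3 give a class in $\pi_*R_{(p)}$ with the required property. Clear its denominator by multiplying by an integer congruent to 1 mod $p$. Since $p\in J$, the congruence is unchanged. ∎

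## 6. Proofs of Theorems B and C

We recall some standard facts [R1, Chapter 4]. The ideals $I_n=(p,v_1,\dots,v_{n-1})$ and $I_\infty=(p,v_1,v_2,\dots)$ of $BP_*$ are invariant, and $v_n$ is primitive modulo $I_n$. The spectra $R$ and $MU$ have free even homology, so
$$BP_*R/I_\infty=H_*R,\qquad BP_*MU/I_\infty=H_*MU,$$
compatibly with Hurewicz maps.

**Lemma 6.1.** Let $j\ge j_0+r-1$. For every homogeneous $x\in\pi_*MU$ there is $y\in\pi_*R$ such that $\iota(y)$ and $x^{p^j}$ have the same degree and the same Hurewicz image in $H_*MU$.

*Proof.* Let $J$ be the kernel of the comodule algebra map
$$C\to BP_*MU/I_\infty=H_*MU.$$
Since $\Gamma$ is flat over $BP_*$, the ideal $J$ is a subcomodule, and $C/J=\iota_*H_*R$ is a subcomodule of $H_*MU$.

The Hurewicz image $\bar x\in H_*MU$ is primitive. By Lemma 3.2(a), $\bar x^{\,q}$ lies in $C/J$. Theorem 5.1 with $c=\bar x^{\,q}$ proves the lemma for $j=j_0+r-1$. For larger $j$, take powers. ∎

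### Proof of Theorem B

(1) The Hurewicz image in $H_*MU$ determines the Chern numbers mod $p$. Choose $j\geq j_0+r-1$ with $p^j\ge\ell+1$. Then $\dim M^{p^j}\ge2\ell+2$. Apply Lemmas 6.1 and 3.1.

(2) Let $j'$ be the exponent given by (1) for $p=2$. By Milnor's theorem [Mi], $M\times M$ is unoriented bordant to a stably complex manifold $Z$. By (1), $Z^{2^{j'}}$ has the same Chern numbers mod 2 as an $\ell$-connected stably complex manifold $Z'$.

For a stably complex manifold, $w_{2i}$ is the reduction of $c_i$ and the odd Stiefel–Whitney classes vanish. So $Z'$ and $M^{2^{j'+1}}$ have the same Stiefel–Whitney numbers. By Thom's theorem they are unoriented bordant. This proves (2) with $j=j'+1$.

For the last assertion, take $M=\mathbb{RP}^{2m}$. The parity of the Euler characteristic is an unoriented bordism invariant. We obtain an $\ell$-connected manifold with odd Euler characteristic in dimension $2^{j+1}m$, for every $m\ge1$. For $\ell=2^k-1$ it is $k$-orientable. ∎

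### Proof of Theorem C

**Lemma 6.2.** Let $\varphi:\pi_*MU\to\mathbb Z$ be a genus that is nonzero mod $p$ in some positive degree. Then $\varphi\circ\iota$ is also nonzero mod $p$ in some positive degree.

*Proof.* Quillen's ring map $BP\to MU_{(p)}$ and the multiplication of $MU$ give a ring map $BP_*MU\to\pi_*MU_{(p)}$. Compose it with $\varphi$ mod $p$. The result is a ring map
$$\Phi:BP_*MU\to\mathbb F_p\qquad\text{with}\qquad\Phi(h(x))=\varphi(x)\bmod p.$$

*Case 1: $\Phi(v_n)=0$ for all $n\geq1$.* Then $\Phi$ factors through $H_*MU$. Choose $x$ of positive degree with $\varphi(x)\not\equiv0$ mod $p$, and take $y$ as in Lemma 6.1. Then $\varphi(\iota y)\equiv\varphi(x)^{p^j}\not\equiv0$.

*Case 2: there is a least $n\geq1$ with $\Phi(v_n)\ne0$.* Apply Theorem 5.1 with $J=I_nC$ and $c=v_n$. The resulting class $y$ has positive degree. Since $\Phi\circ\iota_*$ annihilates $J$, we get $\varphi(\iota y)\equiv\Phi(v_n)^{p^{j_0}}\ne0$. ∎

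Write $\log Q(t)=\sum_{n\geq1} a_nt^n$, so that
$$\varphi(M)=\Big\langle\exp\Big(\sum a_ns_n(TM)\Big),[M]\Big\rangle.\tag{6}$$

*(i) implies (ii).* If $\varphi$ takes the value 1 in a positive degree, then no prime divides all its values there. If $\log Q$ were a polynomial of degree at most $m$, then (6) would vanish on every $2m$-connected manifold.

*(ii) implies (i).* Choose $n\ge r$ with $a_n\ne0$. Consider the class
$$z^{n-r}\in\pi_{2n-2r}MU=\pi_{2n}W.$$
It maps to a generator of $\pi_{2n}BU$. On the corresponding bundle over $S^{2n}$, the class $s_n$ takes the value $\pm n!$, and all decomposable characteristic classes vanish.

We have $H_{2n}(W;\mathbb Q)\cong\pi_{2n}R\otimes\mathbb Q$. So a nonzero multiple of the homology class of this sphere comes from some $y_0\in\pi_{2n}R$. The decomposable Chern numbers of $\iota(y_0)$ vanish, and its $s_n$-number does not. By (6), $\varphi(\iota y_0)\ne0$.

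The spectrum $R$ does not depend on $p$. For each of the finitely many primes $p$ dividing $\varphi(\iota y_0)$, Lemma 6.2 gives a class $y_p\in\pi_*R$ of positive degree with $p\nmid\varphi(\iota y_p)$.

Replace $y_0$ and the $y_p$ by powers, so that they all have the same degree and this degree is at least $2\ell+2$. Their genera still have greatest common divisor 1. Some integer combination of them therefore has genus 1. By Lemma 3.1 it is represented by an $\ell$-connected stably complex manifold.

*The signature.* Here $Q(t)=t/\tanh t$. This function has poles, so it is not the exponential of a polynomial. Also $\mathbb{CP}^2$ has signature 1. So (ii) holds, and there are $\ell$-connected manifolds of signature 1 for every $\ell$. ∎

## References

* [BH] A. Borel, F. Hirzebruch, *Characteristic classes and homogeneous spaces I*, Amer. J. Math. 80 (1958).
* [Ca] C. Carrick, *Chromatic defect, Wood's theorem, and higher real K-theories*, arXiv:2402.17519.
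* [CHY] H. Chatham, J. Hahn, A. Yuan, *Wilson spaces, Snaith constructions, and elliptic orientations*, arXiv:1910.04616.
* [FH] W. Fulton, J. Harris, *Representation Theory: A First Course*, Springer, 1991.
* [Hab] W. Haboush, *Reductive groups are geometrically reductive*, Ann. of Math. 102 (1975).
* [H1] R. S. Hoekzema, *Manifolds with odd Euler characteristic and higher orientability*, Int. Math. Res. Not.; arXiv:1704.06607.
* [H2] R. S. Hoekzema, *Orientability of high-dimensional manifolds with odd Euler characteristic*, arXiv:2007.05451.
* [HSV] R. S. Hoekzema, L. Stehouwer, S. Veselá, *SKK groups of manifolds and non-unitary invertible TQFTs*, arXiv:2504.07917.
* [HS] M. J. Hopkins, J. H. Smith, *Nilpotence and stable homotopy theory II*, Ann. of Math. 148 (1998).
* [Hov] M. Hovey, *$v_n$-elements in ring spectra and applications to bordism theory*, Duke Math. J. 88 (1997).
* [HR] M. Hovey, D. C. Ravenel, *The 7-connected cobordism ring at $p=3$*, Trans. Amer. Math. Soc. 347 (1995).
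* [Kr] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999).
* [LMS] L. G. Lewis, J. P. May, M. Steinberger, *Equivariant Stable Homotopy Theory*, Lecture Notes in Math. 1213, Springer, 1986.
* [MNN] A. Mathew, N. Naumann, J. Noel, *Derived induction and restriction theory*, Geom. Topol. 23 (2019).
* [McT] C. McTague, *The Cayley plane and string bordism*, Geom. Topol. 18 (2014).
* [Mi] J. Milnor, *On the Stiefel–Whitney numbers of complex manifolds and of spin manifolds*, Topology 3 (1965).
* [MM] J. Milnor, J. Moore, *On the structure of Hopf algebras*, Ann. of Math. 81 (1965).
* [Na] M. Nakagawa, *The mod 2 cohomology ring of the symmetric space EVI*, J. Math. Kyoto Univ. 41 (2001).
* [R1] D. C. Ravenel, *Complex Cobordism and Stable Homotopy Groups of Spheres*, Academic Press, 1986.
* [R2] D. C. Ravenel, *Nilpotence and Periodicity in Stable Homotopy Theory*, Ann. of Math. Studies 128, 1992.
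* [RW] D. C. Ravenel, W. S. Wilson, *The Hopf ring for complex cobordism*, J. Pure Appl. Algebra 9 (1977).
* [Wi] W. S. Wilson, *The Ω-spectrum for Brown–Peterson cohomology, Part I*, Comment. Math. Helv. 48 (1973).
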